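\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{{\rm i}}
\newcommand{\K}{\mathsf K}
\newcommand{\sT}{\mathsf T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bn}{\mathbf n}
\newcommand{\ov}{\overline}
\newcommand{\un}{\underline}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

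\title[Long time existence for rough periodic water waves]{Balanced quintic energy estimates and long time existence for rough periodic gravity water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study gravity water waves in infinite depth with a periodic one-dimensional interface. Berti, Feola and Pusateri showed that data of size $\e$ in a very regular Sobolev space give solutions which stay of size $\e$ for times of order $\e^{-3}$. We prove this for an interface in $H^{s+1/2}$ and a surface velocity in $H^s$, for every $s>13/12$. The scaling exponent is $s=1$. The time $\e^{-3}$ was known for $s\geq2$, and local existence for $s\geq5/4$. We also prove that all small and sufficiently regular standing waves exist for times of order $\e^{-3}\log(1/\e)$.

The proof rests on $(1)$ an exactly cubic form of the equations; $(2)$ an explicit coordinate in which the gradient of the transport velocity is cubic; $(3)$ a quartic normal form, which gives a scale invariant quintic energy inequality; $(4)$ an interaction Morawetz estimate.
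\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider an incompressible, irrotational perfect fluid which moves under unit gravity in the domain $\{(x,y)\in\T\times\R:\ y<\eta(t,x)\}$, where $\T=\R/2\pi\Z$. Let $\psi$ be the trace of the velocity potential on the free surface, and let $G(\eta)$ be the Dirichlet--Neumann operator. The motion obeys
\begin{equation}\label{ww}
\pa_t\eta=G(\eta)\psi,\qquad
\pa_t\psi=-\eta-\frac12\psi_x^2+\frac12\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{1+\eta_x^2}.
\end{equation}
We always take $\eta$ and $\psi$ with zero mean, a condition preserved by the flow. The velocity at the surface has components
\[
B=\frac{G(\eta)\psi+\eta_x\psi_x}{1+\eta_x^2},\qquad V=\psi_x-\eta_xB,
\]
and we measure solutions by
\[
\|(\eta,\psi)\|_{X^s}:=\|\eta\|_{H^{s+\frac12}}+\|\psi\|_{H^{s+\frac12}}+\|V\|_{H^s}+\|B\|_{H^s}.
\]
The scaling $\eta\mapsto\lambda^{-1}\eta(\lambda^{1/2}t,\lambda x)$ singles out the exponent $s=1$.

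Berti, Feola and Pusateri \cite{BFP} conjugated \eqref{ww} to its integrable Birkhoff normal form of degree four. They deduced that data of size $\e$ in $X^s$ give solutions which remain small up to times $\e^{-3}$, provided $s$ exceeds a large unspecified number. They expected this time to be optimal, because of the five-wave resonances.

We improve their existence theorem in two directions. For general data we lower the regularity to $s>13/12$. For standing waves, by which we mean solutions even in $x$, we go past the time $\e^{-3}$.

\subsection{Main results}
Let $Z(t,\cdot)$ be a conformal map of the lower half-plane onto the fluid domain, lifted to the plane, with $Z(\al+2\pi)=Z(\al)+2\pi$. On the real axis set
\[
Y:=1-1/Z_\al,\qquad R:=(V-\ii B)\circ\Re Z,\qquad \|(Y,R)\|_s:=\|Y\|_{H^{s-\frac12}}+\|R\|_{H^s}.
\]
For small solutions and $s>1$ this norm is equivalent to that of $X^s$ (Lemma \ref{lem:norms}). Denoting by $f_m$, $m=1,2,4,\dots$, the Littlewood--Paley pieces of $f$, put
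\begin{equation}\label{defK}
d_m:=\|Y_m\|_{L^\infty}+m^{1/2}\|R_m\|_{L^\infty},\qquad \K:=\sum_m\big(m^{1/6}d_m\big)^3 .
\end{equation}

\begin{theorem}{\bf (Balanced quintic energy inequality)}\label{thm:energy}
Let $s>1$. There are $\delta_*>0$ and a functional $E_s(Y,R)$ such that every smooth solution of \eqref{ww} with $\sup_m m^{1/12}d_m\leq\delta_*$ satisfies
\begin{equation}\label{energy}
E_s\sim_s\|(Y,R)\|_s^2,\qquad \Big|\frac d{dt}E_s\Big|\lesssim_s\K\,E_s .
\end{equation}
\end{theorem}

Combined with a dispersive bound for $\K$, this gives our main result.

\begin{theorem}{\bf (Long time existence)}\label{thm:main}
Let $s>13/12$. There are $\e_0,c_0,C>0$ such that, if $\|(\eta_0,\psi_0)\|_{X^s}\leq\e\leq\e_0$, then \eqref{ww} has a solution with this datum on $[-T_\e,T_\e]$, continuous in $X^{s'}$ for all $s'<s$, with
\[
T_\e=c_0\e^{-3},\qquad \sup_{|t|\leq T_\e}\|(\eta,\psi)(t)\|_{X^s}\leq C\e .
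\]
If the datum is $C^\infty$, so is the solution, however large its higher norms are. If $s>3/2$, the solution is unique and continuous in $X^s$.
\end{theorem}

The last result concerns the time of existence.

\begin{theorem}{\bf (Standing waves)}\label{thm:even}
There are absolute constants $s_1>\mu_1>0$ with the following property. For every $s\geq s_1$ there are $\e_0,c_0,C>0$ such that, if $(\eta_0,\psi_0)$ is even in $x$ and $\|(\eta_0,\psi_0)\|_{X^s}\leq\e\leq\e_0$, then the solution exists for
\[
|t|\leq c_0\,\e^{-3}\log(1/\e),
\]
and on this interval $\|(\eta,\psi)\|_{X^{s-\mu_1}}\leq C\e$ and $\|(\eta,\psi)\|_{X^s}\leq\e^{9/10}$.
\end{theorem}

We add some comments.

\begin{enumerate}
\item The integral $\int\K\,dt$ is scale invariant. The half derivative which scaling requires is shared equally among the three factors. With the Sobolev embedding alone, \eqref{energy} gives Theorem \ref{thm:main} for $s\geq7/6$.

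\item For $13/12<s<5/4$ even short time existence appears to be new. We make no uniqueness claim in this range. In contrast with \cite{BFP}, the solution in Theorem \ref{thm:main} is bounded in the same norm as the datum.

\item We do not reach the whole subcritical range: $1<s\leq13/12$ remains open. Heuristically, $13/12$ is the limit of any argument which bounds $\K$. An envelope soliton of frequency $k$ and steepness $\delta$ has $X^s$ norm $k^{s-1}\delta^{1/2}$, while $\K\sim k^{1/2}\delta^3$.

\item Theorem \ref{thm:even} requires no non-resonance condition. We do not know whether it holds without the symmetry, see Remark \ref{rem:even}.
\end{enumerate}

We use the local theory in the following form, taken from \cite[Theorem 1.3]{BFP}.

\begin{theorem}[Local existence \cite{ABZ}]\label{thm:local}
Let $s>3/2$. Every datum in $X^s$ gives a unique local solution of \eqref{ww} which is continuous in $X^s$. It can be continued in $X^s$ as long as its $X^5$ norm stays bounded.
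\end{theorem}

\subsection{Literature}
All exponents below are converted to the scale $X^s$.

\smallskip
\emph{Local well-posedness.} The large data theory begins with Wu \cite{Wu97}. Alazard--Burq--Zuily \cite{ABZ} reached $s>3/2$, Hunter--Ifrim--Tataru \cite{HIT} $s=3/2$, and Ai \cite{Ai} $s>11/8$. Ai--Ifrim--Tataru \cite{AIT} introduced balanced cubic energy estimates, in which the growth rate is $\sum_m(m^{1/4}d_m)^2$. They obtained well-posedness and the lifespan $\e^{-2}$ for $s\geq5/4$, and announced a further improvement of the local theory by Strichartz estimates. Theorem \ref{thm:energy} is the analogue of their energy estimate at the next degree of homogeneity.

\smallskip
\emph{The time $\e^{-3}$.} The formal integrability at degree four is due to Dyachenko--Zakharov \cite{DZ} and Craig--Worfolk \cite{CW}. After \cite{BFP}, Wu \cite{Wu20} built explicit quintic energies from material derivatives. She obtained the time $\e^{-3}$ when a scale invariant norm and the norm one derivative above it are small, which corresponds to $s=2$. Her result, stated on the line with an indication of the periodic case, is the closest to ours. It allows large slopes, which we do not. Deng--Ionescu--Pusateri \cite{DIP} proved quintic energy inequalities on large tori for smoother data.

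\smallskip
\emph{Longer times.} He--Xiao--Cao \cite{HXC} reach $\e^{-5}$ for very regular data whose actions satisfy a non-resonance condition, and $\e^{-N}$ near special profiles. With constant vorticity, Langella--Maspero--Murgante--Terracina \cite{LMMT} construct small solutions whose Sobolev norms grow. See \cite{Berti} for a survey.

\subsection{Strategy of the proof}\label{sec:strategy}
\

\emph{Step 1: A cubic system.} In Section \ref{sec:holo} we choose two holomorphic unknowns $v,w$ whose projected equations have an explicit cubic source. Every monomial of the source contains exactly one conjugated factor, and for such monomials all four-wave resonances are trivial. The unknowns and the identity are variants of those of Wu \cite{Wu20}. The symbol which appears is the one in the formal model of \cite{DKZ}.

\smallskip
\emph{Step 2: Reduction of the transport term.} At our regularity the transport velocity is not Lipschitz. We introduce a coordinate $\kappa$ in which its gradient is $O(\K)$, and in Section \ref{sec:red} we localize in frequency with respect to $\kappa$. This refines the coordinate of Wu \cite{Wu09}, which makes the velocity quadratic. It takes the place of the paradifferential flows of \cite{BFP}.

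\smallskip
\emph{Step 3: Normal form.} In Section \ref{sec:nf} we remove the quartic terms from the local conservation laws. We correct energies rather than unknowns, as in \cite{HIT}. The division by the phase follows the pattern known for cubic Schr\"odinger equations \cite{KT,IT1} and involves no small divisors.

\smallskip
\emph{Step 4: Dispersion and convexity.} In Section \ref{sec:lte} we bound $\K$ on unit time intervals by an interaction Morawetz estimate \cite{PV}. The idea of applying such an estimate to normal form corrected densities is due to Ifrim--Tataru \cite{IT1,IT2}. For standing waves the quartic normal form is a definite function of the actions, and we confine these by Lochak's method \cite{Lo}. As in \cite{HXC}, the actions are studied at a lower regularity than the energy.

\section{Functional setting and multilinear calculus}\label{sec:funct}

We write $f'=\pa_\al f$, $\Delta_hf=f(\al)-f(\al-h)$ and $\|f\|_r=\|f\|_{L^r(\T)}$. Integrals in $h$ are over $\R$. Let $P$ be the projector on the modes $e^{-\ii\xi\al}$ with $\xi\geq1$, and $\bar P$ the projector on their conjugates. We call $f$ \emph{holomorphic} if $Pf=f$, and then $|D|f=\ii f'$. Both $Y$ and $R$ are holomorphic.

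The letters $j,k,l,m,n$ denote powers of two $\geq1$. Fix a real smooth $\phi$, supported in $[1/2,2]$, with $\sum_n\phi(\xi/n)=1$ for $\xi\geq1$. We set $f_n=\phi(|D|/n)f$, and $f_{\leq x}$ is the mean of $f$ plus $\sum_{n\leq x}f_n$. We abbreviate $f_{[n]}:=f_{\leq n/C_0}$, where $C_0=2^{10}$. Finally, $\Phi_n$ stands for any operator which multiplies $e^{-\ii\xi\al}$ by $\varphi(\xi/n)$, with $\varphi\in C_c^\infty(0,\infty)$ real.

Until the end of Subsection \ref{sec:mor} the solution is smooth, $s>1$ is fixed, and implicit constants may depend on $s$.

\begin{definition}{\bf (Frequency envelopes)}
We set
\begin{align*}
\delta_n&:=\sup_m d_m\min\{(m/n)^{1/12},(m/n)^{1/5}\},\\
e_n&:=\sup_m\big(\|Y_m\|_2+m^{1/2}\|R_m\|_2\big)\min\{(m/n)^{s/2},(m/n)^{s}\}.
\end{align*}
We denote by $O_n$ any function with $\|O_n\|_\infty\lesssim\delta_n$ and $\|O_n\|_2\lesssim e_n$. A function has \emph{order} $\mu\in\{0,\frac12\}$ if $f_n=n^{-\mu}O_n$ for all $n$.
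\end{definition}

We assume that $\delta_1=\sup_m m^{1/12}d_m$ is small. The sequences $n^{1/12}\delta_n$ and $n^{s/2}e_n$ are nonincreasing, while $n^{1/5}\delta_n$ and $n^se_n$ are nondecreasing. So $\delta_n$ and $n^{1/2}e_n$ decrease geometrically, and $n^{1/2}\delta_n^2$ and $n\delta_n^3$ increase geometrically. We use this to sum dyadic series without comment. Since $\frac1{12}<\frac16<\frac15$ and $\frac s2<s-\frac12<s$,
\begin{equation}\label{env}
\sum_n n^{1/2}\delta_n^3\sim\K,\qquad \sum_n n^{2s-1}e_n^2\sim\|(Y,R)\|_s^2 .
\end{equation}

\begin{lemma}{\bf (Products and commutators)}\label{lem:prod}
Let $f,g$ have orders $\mu,\mu'$.
\begin{enumerate}
\item[(i)] $|\Delta_hf|\lesssim n^{-\mu}\delta_n\la nh\ra^{\mu+1/5}$. Hence the commutator of $f$ with a convolution of kernel $O(n\la nh\ra^{-2})$ has norm $O(n^{-\mu}\delta_n)$ on every $L^r$.
\item[(ii)] If $\mu=\mu'=0$ and $f,g$ are bounded, then smooth functions of $(f,g)$ have order $0$, and $\Phi_n(fg)=f\Phi_ng+g\Phi_nf+\delta_nO_n$.
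\item[(iii)] $[\Phi_n,f]g'=\sum_{m\gtrsim n}m^{1-\mu-\mu'}\delta_mO_m$. The same holds with $\Phi_n$ replaced by the cutoff $g\mapsto g_{[n]}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), sum the bounds $|\Delta_hf_m|\lesssim\min(1,m|h|)m^{-\mu}\delta_m$.

For (ii), telescoping writes $F(f)$, up to a constant, as $\sum F^{(m)}f_m$ with $\|\pa^NF^{(m)}\|_\infty\lesssim m^N$. Hence $F(f)_n=\sum_m\min(1,m/n)^NO_m=O_n$, and likewise for two arguments. Next let $f^\sharp,g^\sharp=O_n$ be the parts of $f,g$ above a small multiple of $n$. Then $\Phi_n(fg)=\Phi_n(fg^\sharp+gf^\sharp-f^\sharp g^\sharp)$, and (i) applies.

For (iii), decompose $g=\sum g_m$ and use (i) when $m\sim n$. Otherwise only the frequencies $\gtrsim\max(m,n)$ of $f$ contribute.
\end{proof}

\noindent{\bf The coefficients.} Define
\[
\Gamma(f,g):=\frac1{2\pi}\int\frac{\Delta_hf\,\ov{\Delta_hg}}{h^2}\,dh .
\]
On holomorphic inputs of frequencies $\xi_1,\xi_2$ its symbol is $\min(\xi_1,\xi_2)$. We set
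\begin{equation}\label{coef}
\begin{gathered}
\rho=1-Y,\quad c=|\rho|^2,\quad A=1+\Gamma(R,R),\quad M=2\Im\Gamma(Y,R),\quad \gamma=A/c,\\
p=(c,A),\qquad \sT f=P[\bar\rho f],\qquad v=\sT R,\qquad w=\sT Y=-Pc .
\end{gathered}
\end{equation}
Note that $\sT=\sT P$. Grouping the dyadic pieces by the larger input frequency $m$, we get
\begin{equation}\label{AM}
A-1=\sum_mA^{(m)},\quad M=\sum_mM^{(m)},\qquad A^{(m)}=\delta_mO_m,\quad M^{(m)}=m^{1/2}\delta_mO_m,
\end{equation}
where the $m$-th terms have frequencies $\lesssim m$. Thus $Y,c,A,\gamma,w$ have order $0$, and $R,v$ have order $1/2$. Moreover
\begin{equation}\label{lin}
\begin{gathered}
\Phi_nv=\bar\rho\,\Phi_nR+n^{-1/2}\delta_nO_n,\qquad \Phi_nw=\bar\rho\,\Phi_nY+\delta_nO_n,\\
\Phi_n\gamma=\gamma c^{-1}\bar\rho\,\Phi_nY+\delta_nO_n .
\end{gathered}
\end{equation}
Indeed $\Phi_n\sT f$ only involves the frequencies $\gtrsim n$ of $f$, so Lemma \ref{lem:prod}(i) gives the first two formulas. The third is Lemma \ref{lem:prod}(ii) applied to $c\gamma=A$.

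We also need the truncated coefficients
\[
A^{[n]}=1+\Gamma(R_{[n]},R_{[n]}),\qquad \Gamma^{[n]}=\Gamma(Y_{[n]},R_{[n]}),\qquad p^{[n]}=(|\rho_{[n]}|^2,A^{[n]}).
\]
They satisfy
\begin{equation}\label{trunc}
\begin{gathered}
A-A^{[n]}=\delta_nO_n,\qquad |\pa_\al A^{[n]}|\lesssim n\delta_n^2,\qquad |\Gamma^{[n]}|\lesssim n^{1/2}\delta_n^2,\\
|p-p^{[n]}|+n^{-1}|\pa_\al p^{[n]}|\lesssim\delta_n .
\end{gathered}
\end{equation}

\noindent{\bf Trilinear operators.} We consider operators on three holomorphic inputs, the second of which is conjugated. The input frequencies are $\xi_1,\xi_2,\xi_3$, and the output frequency is $\xi_4=\xi_1-\xi_2+\xi_3$. A \emph{block} is a dyadic quadruple $\bn=(n_1,\dots,n_4)$ whose two largest entries are comparable. Given a block, $n$, $l$ and $j$ denote its largest, third largest and smallest entry.

\begin{definition}{\bf (Symbols)}
A \emph{symbol of size $S$} on $\bn$ is a real smooth function $\fm(p,\xi_1,\dots,\xi_4)$, defined for $p$ near $(1,1)$ and supported in $\xi_i\sim n_i$, all of whose derivatives in the variables $p$ and $\xi_i/n_i$ are $O(S)$.

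An \emph{operator of size $S$} is a finite sum of operators with multiplier $\fm\,\ell(\xi_1-\xi_2)$, up to the exchange of the inputs $1$ and $3$. Here $p$ is evaluated at the output point $\al$. The factor $\ell$ is $1$ or, only if $n_1\sim n_2$ and $n_3\sim n_4$, it may be $\ell(\xi)=j^{-1}|\xi|\chi(\xi/j)$ with $\chi\in C_c^\infty$ real and even.
\end{definition}

All our symbols are independent of the solution, and their bounds are uniform in the block. Expanding $\fm$ in Fourier series on its support, an operator of size $S$ is $S$ times a rapidly convergent real combination of operators
\begin{equation}\label{sep}
(f,g,\tilde f)\mapsto \fm_0(p)\,\Phi_{n_4}\big[L(\Phi_{n_1}f\,\ov{\Phi_{n_2}g})\,\Phi_{n_3}\tilde f\big],\qquad L=\ell(D).
\end{equation}
When $L\neq{\rm Id}$ its kernel is $O(j\la jh\ra^{-2})$. So \eqref{sep} obeys H\"older's inequality, with $L^\infty$ allowed.

On a block the number $\xi_1-\xi_2=\xi_4-\xi_3$ has a fixed sign unless $n_1\sim n_2$ and $n_3\sim n_4$. In that case its modulus equals $j\ell(\xi_1-\xi_2)$. The same applies to $\xi_3-\xi_2$. Therefore the multipliers
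\begin{equation}\label{mins}
\min_{i\leq4}\xi_i=\tfrac12\big(\xi_1+\xi_3-|\xi_1-\xi_2|-|\xi_3-\xi_2|\big),\qquad \min(\xi_1,\xi_2),\qquad (\xi_2-\xi_3)_+
\end{equation}
give on each block operators of sizes $j$, $\min(n_1,n_2)$ and $\min(n_1,n_2)$ respectively.

\begin{definition}{\bf (Admissible cubic terms)}
For a block with $n_4=k$ let
\[
S_\bn:=n^{1/2}\prod_{i=1}^3\min(1,n_i/k)^{1/2}.
\]
A function is an \emph{admissible cubic term} at frequency $k$ if it has the form $\bar\rho\sum_{\bn:\,n_4=k}\mathsf G_\bn$, where $\mathsf G_\bn$ is a sum of boundedly many operators of size $S_\bn$ applied to inputs chosen among $Y$ and $|D|^{1/2}R$.
\end{definition}

If two inputs are below $k$, then $S_\bn\sim(jl/k)^{1/2}$. If two inputs are $\gtrsim k$, then $S_\bn\gtrsim j^{1/2}$.

\begin{lemma}{\bf (Summation)}\label{lem:sum}
Let $m,m'$ be the two smaller numbers among $n_1,n_2,n_3$, and put $c_\bn:=S_\bn l^{-1/2}e_n^2\delta_l\delta_j$. Summing over the blocks with $n_4=k$,
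\begin{align}
\sum S_\bn e_n\delta_m\delta_{m'}&\lesssim k^{1/2}\delta_k^2e_k,& \sum S_\bn e_n\delta_m\delta_{m'}\delta_j&\lesssim\K e_k,\label{sum3}\\
\sum c_\bn&\lesssim\delta_k^2e_k^2,& \sum c_\bn n^{1/2}\delta_j&\lesssim\K e_k^2.\label{sum4}
\end{align}
\end{lemma}

\begin{proof}
We have $\sum_{n\geq k}n^{1/2}e_n\lesssim k^{1/2}e_k$, and $\sum_m\min(1,m/k)^{1/2}\delta_m^i\lesssim\delta_k^i$ for $i=1,2$. Since $\delta_j\leq\delta_k+\delta_m+\delta_{m'}$ and $k^{1/2}\delta_k^3\lesssim\K$, this gives \eqref{sum3}. Next, $S_\bn\leq(nlj)^{1/2}/k$, so $c_\bn\leq k^{-1}(nj)^{1/2}e_n^2\delta_l\delta_j$. Sum over $l\geq j$, then over $j\leq k$ and $n\geq k$, and use \eqref{env}.
\end{proof}

By \eqref{sum3}, an admissible cubic term has $L^2$ norm $O(k^{1/2}\delta_k^2e_k)$. Also, a relative error $\delta_j$ in each block produces a total error $O(\K e_k)$ in $L^2$.

\section{Holomorphic form of the water waves equations}\label{sec:holo}

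\subsection{The cubic system}
We recall the equations in conformal variables \cite{Wu97,HIT}. The surface particles move in $\al$ with a real velocity $b$. With $D_t=\pa_t+b\pa_\al$ we have $D_tZ=\bar R$. Since $\bar P[\rho Z_t]=0$, it follows that $Pb=v$, so $b$ has order $1/2$. Comparing symbols,
\begin{equation}\label{bprime}
|D|v=\bar\rho|D|R+\Gamma(R,Y),\qquad b'=2\Re(\bar\rho R')-M .
\end{equation}
The pressure gradient is normal to the surface, so $Z'(D_tR-\ii)$ is purely imaginary. It is also the sum of $\bar RR'-\ii$ and a holomorphic function, which forces it to equal $-\ii A$. Differentiating $D_tZ=\bar R$ as well, we arrive at
\begin{equation}\label{RY}
D_tR=\ii-\ii A\rho,\qquad D_tY=\ii c|D|R+\rho M .
\end{equation}
Introduce the trilinear operator
\[
\cM(f,g,\tilde f):=P\big[f\,\Gamma(\tilde f,g)+\tilde f\,\Gamma(f,g)-f\tilde f\,\ov{|D|g}\big],
\]
whose multiplier, for $\xi_4>0$, is $\min(\xi_1,\dots,\xi_4)$.

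\begin{proposition}{\bf (Cubic system)}\label{prop:cubic}
Up to functions of $t$ alone,
\begin{equation}\label{vw}
D_tv=\ii\,(w+\sT N_1+H_1),\qquad D_tw=\ii\,(c|D|v+\sT N_2+H_2),
\end{equation}
where
\begin{align*}
N_1&=\cM(R,R,Y)-\cM(R,Y,R),& H_1&=-\bar P[\bar v|D|v],\\
N_2&=\cM(Y,R,Y)-\cM(Y,Y,R),& H_2&=\bar P[\bar w|D|v-\bar v|D|w].
\end{align*}
\end{proposition}

\begin{proof}
For holomorphic $f$,
\[
PD_t\sT f=P\big[\bar\rho D_tf+fD_t\bar\rho-b\,\pa_\al\bar P(\bar\rho f)\big].
\]
In the last term $b$ may be replaced by $\bar\rho R$, since $P[b-\bar\rho R]=0$. We have
\begin{gather*}
\pa_\al\bar P(\bar\rho f)=-\ii f\ov{|D|Y}+\ii\Gamma(f,Y),\\
D_t\bar\rho=\ii\bar\rho\big((1-Y)\ov{|D|R}+\Gamma(Y,R)-\Gamma(R,Y)\big).
\end{gather*}
Using also $P[f\ov{|D|R}]=P\Gamma(f,R)$, we find
\[
PD_t\sT f=\sT\big[D_tf+\ii\rho\,\Gamma(f,R)+\ii\cM(f,R,Y)-\ii\cM(f,Y,R)\big].
\]
By \eqref{bprime} and \eqref{RY}, $D_tf+\ii\rho\Gamma(f,R)$ equals $\ii Y$ for $f=R$, and $\ii\rho|D|v$ for $f=Y$. This is the holomorphic part of \eqref{vw}. The antiholomorphic part follows from $\bar PD_tf=-\ii\bar P[\bar v|D|f]$ and $\bar Pc=-\bar w$.
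\end{proof}

\subsection{An almost Lagrangian coordinate}
Let $\kappa$ be a primitive of $\gamma=A/c$. Thus $d\kappa=\gamma\,d\al$ and $\pa_\kappa=\gamma^{-1}\pa_\al$. Define $\tau$ by
\begin{equation}\label{deftau}
\pa_t\gamma+(b\gamma)'=\tau\gamma,\qquad\text{so that}\qquad \frac d{dt}\int_\T F\,d\kappa=\int_\T(D_t+\tau)F\,d\kappa .
\end{equation}
This is the gradient of the transport velocity in the coordinate $\kappa$.

\begin{proposition}{\bf (The transport term is cubic)}\label{prop:tau}
For all $n$,
\begin{gather}
\|\tau\|_\infty\lesssim\K,\qquad \|\tau\gamma-(\tau\gamma)_{[n]}\|_2\lesssim(\K+n^{1/2}\delta_n^2)e_n,\label{tau}\\
\|D_tA^{[n]}+2A^{[n]}\Im\Gamma^{[n]}\|_\infty\lesssim\K.\label{DtA}
\end{gather}
\end{proposition}

\begin{proof}
By \eqref{bprime} and \eqref{RY}, $D_t\log c=b'-M$. Hence $A\tau=D_tA+AM$. Differentiate the integral which defines $A$, using \eqref{RY} and $\Delta_h(A\rho)=A\Delta_h\rho+\rho(\al-h)\Delta_hA$. The term $A\Delta_h\rho$ cancels $AM$, and we are left with
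\begin{equation}\label{tauid}
D_tA+AM=\frac1\pi\Im\int\rho(\al-h)\frac{\Delta_hA\,\ov{\Delta_hR}}{h^2}\,dh-\frac1{2\pi}\int\frac{\Delta_hb}{h^2}\,\pa_h|\Delta_hR|^2\,dh .
\end{equation}

Consider the first integral. If $|h|\sim1/l$, or if $|h|\geq1=l$, then $|\Delta_hA|\lesssim\delta_l^2$ and $|\Delta_hR|\lesssim l^{-1/2}\delta_l$. So the integral is $O(\K)$. To produce frequencies $\gtrsim n$ it must contain a piece $Y_m$, $A^{(m)}$ or $R_m$ with $m\gtrsim n$. In $L^2$ these contribute, respectively,
\[
\K e_m,\qquad \delta_me_m\sum_l\min(l,m)l^{-1/2}\delta_l,\qquad m^{-1/2}e_m\sum_l\min(l,m)\delta_l^2 .
\]
The last two quantities are $O(m^{1/2}\delta_m^2e_m)$.

The second integral is trilinear in functions of order $1/2$. Group its dyadic pieces by the largest frequency $m$, and integrate by parts whenever $\pa_h$ falls on the factor of frequency $m$. The increment of this factor is $\min(1,m|h|)m^{-1/2}O_m$. Each of the other two factors $g$ satisfies
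\[
|g'|\lesssim m^{1/2}\delta_m,\qquad |\Delta_hg|\lesssim m^{-1/2}\delta_m\min\{m|h|,(m|h|)^{7/10}\}.
\]
So the $m$-th group is $m^{1/2}\delta_m^2O_m$, and it has frequencies $\lesssim m$. Since $\tau\gamma=A\tau/c$ and $1/c$ has order $0$, we obtain \eqref{tau}.

For \eqref{DtA} write $(\pa_t+b_{[n]}\pa_\al)R_{[n]}=\ii-\ii A^{[n]}\rho_{[n]}+\varpi$. The function $\varpi$ has frequencies $\lesssim n$, and $|\varpi|\lesssim\delta_n^2$ by \eqref{RY}, Lemma \ref{lem:prod}(iii) and \eqref{trunc}. Thus \eqref{tauid} holds for the truncated functions, with the two additional terms $2\Re\Gamma(\varpi,R_{[n]})$ and $(b-b_{[n]})\pa_\al A^{[n]}$. Both are $O(n^{1/2}\delta_n^3)$, and the integrals are bounded as before.
\end{proof}

To differentiate the normal form corrections, much cruder equations will be enough.

\begin{lemma}\label{lem:crude}
Let $\mathcal F_n$ denote any function of the form $\sum_{m\gtrsim n}m^{1/2}\delta_mO_m$. Then
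\begin{gather*}
D_t\Phi_nR=\ii A\Phi_nY+n^{-1/2}\mathcal F_n,\qquad D_t\Phi_nY=\ii c|D|\Phi_nR+\mathcal F_n,\\
D_tp^{[n]}=\mathcal F_n+O_{L^\infty}(n^{1/2}\delta_n+\K).
\end{gather*}
\end{lemma}

\begin{proof}
Apply $\Phi_n$, or the cutoff at $n/C_0$, to \eqref{RY}, and use Lemma \ref{lem:prod}(ii)--(iii) and \eqref{AM}. For $m\ll n$ note that $\Phi_n(\rho M^{(m)})=m^{1/2}\delta_m^2O_n$. For $A^{[n]}$ use \eqref{DtA} and \eqref{trunc}.
\end{proof}

\section{Reduction to a frequency localized system}\label{sec:red}

In this section we localize \eqref{vw} at a fixed frequency $k$ with respect to $\kappa$. We write $\un f=f_{[k]}$, $A_*=A^{[k]}$ and $\Gamma_*=\Gamma^{[k]}$. For $q=0,1,\dots$ set
\[
\Pi_q=(\ii\pa_\kappa/k)^q\,\phi(\ii\pa_\kappa/k),\qquad U_{2q}=k^{1/2}\Pi_qv,\qquad U_{2q+1}=\Pi_qw .
\]
Only finitely many $q$ will be used. Let $\Pi_q^0$ be the operator with frozen coefficient. It multiplies $e^{-\ii\xi\al}$ by $(\xi/\gamma k)^q\phi(\xi/\gamma k)$, where $\gamma$ is evaluated at the output point.

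\begin{proposition}{\bf (Localized system)}\label{prop:loc}
We have $\pa_\kappa U_a=-\ii kU_{a+2}$ and
\begin{equation}\label{Ufrozen}
U_{2q}=k^{1/2}\bar\rho\,\Pi_q^0R+\delta_kO_k,\qquad U_{2q+1}=\bar\rho\,\Pi^0_qY+\delta_kO_k .
\end{equation}
There are admissible cubic terms $\mathsf G_a$ such that
\begin{equation}\label{Ueq}
D_tU_a=\ii k^{1/2}A_*U_{a+1}-\big(3\Im\Gamma_*+(-1)^a\,\ii\Re\Gamma_*\big)U_a+\ii\mathsf G_a+O_{L^2}(\K e_k).
\end{equation}
\end{proposition}

We drop the index $q$. Let $K$ be the Schwartz function with $\int K(h)e^{\ii\xi h}dh=\xi^q\phi(\xi)$. For a function $F(\al,\beta)$ put
\[
\mathcal TF(\al)=\int kK(k\Delta_h\kappa)F(\al,\al-h)\,dh,\qquad \mathcal T^0F(\al)=\int kK(k\gamma(\al)h)F(\al,\al-h)\,dh .
\]
Then $\Pi F=\mathcal T[\gamma(\beta)F]$ and $\Pi^0F=\gamma\,\mathcal T^0F$, and these formulas extend $\Pi$ and $\Pi^0$ to functions of two variables. In the bounds below $\beta=\al-h$, and norms are taken in $\al$.

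We say that $F$ is \emph{slow} if $F(\al,\cdot)$ has spectrum in $[-k/8,k/8]$. We say that $F$ has \emph{weight} $\lambda$ if $F=F^\sharp+F^\flat$, with $F^\flat$ slow and
\[
\|F^\sharp\|_2\lesssim\lambda e_k\la kh\ra,\qquad |\pa_\beta F^\flat|\lesssim\lambda k\delta_k\la kh\ra .
\]
The next lemma is proved in Appendix \ref{app}.

\begin{lemma}{\bf (Freezing the coordinate)}\label{lem:freeze}
\
\begin{enumerate}
\item[(i)] $\|(\mathcal T-\mathcal T^0)F\|_2\lesssim\delta_k\sup_h\la kh\ra^{-1}\|F\|_2$.
\item[(ii)] If $F$ is slow, then $\mathcal T^0F=0$ and $\|\mathcal TF\|_2\lesssim e_k\sup_h\la kh\ra^{-1}\|F\|_\infty$.
\item[(iii)] If $F$ has weight $\lambda$, then $\|(\Pi-\Pi^0)F\|_2\lesssim\lambda\delta_ke_k$. If $f$ has order $\mu$, then $(\Pi-\Pi^0)f=k^{-\mu}\delta_kO_k$.
\item[(iv)] If $f=\bar Pf$ has weight $\lambda$, then
$\Pi f=-\gamma^{-1}\Pi^0[(\pa_\al^{-1}P\gamma)f']+O_{L^2}(\lambda\delta_k^2e_k)$.
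\end{enumerate}
\end{lemma}

\begin{remark}\label{rem:weight}
Let $\lambda_m$ be one of the sequences $m^{-1/2}$, $1$, $\delta_m$, $\delta_m^2$, $m^{1/2}\delta_m$, $m^{1/2}\delta_m^2$. Suppose $f=\sum f^{(m)}$, where $f^{(m)}=\lambda_mO_m$ has frequencies $\lesssim m$. Then $f$, $Pf$, $\bar Pf$ and $\sT f$ have weight $\lambda_k$. Indeed, $\pa_\al P$ has norm $O(m)$ in $L^\infty$ on functions with frequencies $\lesssim m$, and only the frequencies $\lesssim m$ of $\bar\rho$ enter $\sT f^{(m)}$.
\end{remark}

\begin{proof}[Proof of Proposition \ref{prop:loc}]
Formula \eqref{Ufrozen} follows from Lemma \ref{lem:freeze}(iii) and \eqref{lin}. For \eqref{Ueq} we apply $\Pi$ to \eqref{vw}. Call a function \emph{negligible} if it is $O(\K e_k)$ in $L^2$, and recall that $k^{1/2}\delta_k^3\lesssim\K$. We write $\equiv$ for equality up to negligible functions and admissible cubic terms.

Inside an operator of size $S_\bn$ we may replace $v,w,\gamma$ by the main terms in \eqref{lin}, and then move the coefficients outside. By Lemma \ref{lem:prod}(i) the relative error is $O(\delta_j)$, so by \eqref{sum3} the total error is negligible. In each use below, the factors $\rho$ and $\bar\rho$ so produced combine into $\bar\rho$ times a real function of $p$.

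\smallskip
\noindent{\sc Step 1. The commutator with $D_t$.} We have $\Pi f=\int K_1(k\Delta_h\kappa)f'(\beta)\,dh$, where $K_1$ is the Schwartz primitive of $K$. This formula is invariant under changes of parameter. Differentiating it in a Lagrangian parameter gives
\[
[D_t,\Pi]f=\mathcal T\Big[f'(\beta)\int_\beta^\al\tau\gamma\Big].
\]
Let $f=w$ or $k^{1/2}v$. For $f-\un f=O_k$ we integrate by parts in $h$ and obtain a kernel $O(\K k\la kh\ra^{-2})$. For $\un f$ we have $|\un f'|\lesssim k\delta_k$, and we split $\tau\gamma$ at frequency $k/C_0$. The low part contributes $O(\K\delta_ke_k)$ by Lemma \ref{lem:freeze}(ii). The high part contributes $O(\delta_k(\K+k^{1/2}\delta_k^2)e_k)$ by \eqref{tau}. So $[D_t,\Pi]f$ is negligible.

\smallskip
\noindent{\sc Step 2. The dispersive term.} Since $c|D|v=A\,\ii\pa_\kappa v$,
\[
\Pi(c|D|v)-A_*\ii\pa_\kappa\Pi v=\mathcal TF,\qquad F=(A(\beta)-A_*(\al))\,|D|v(\beta).
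\]
The function $(A_*(\beta)-A_*(\al))|D|\un v(\beta)$ is slow and is $O(k^{1/2}\delta_k^3\la kh\ra)$. By \eqref{trunc}, the rest of $F$ has $L^2$ norm $O(k^{1/2}\delta_k^2e_k\la kh\ra)$. Hence
\[
\mathcal TF\equiv\mathcal T^0F=\gamma^{-1}\Pi^0\big((A-A_*)|D|v\big)+\gamma^{-1}[\Pi^0,A_*]\,|D|v .
\]
In the first term $\max(n_1,n_2)\gtrsim k$, and by \eqref{mins} the size is
\[
\min(n_1,n_2)(n_1n_2)^{-1/2}n_3^{1/2}\lesssim S_\bn .
\]
In the second term $n_1,n_2\ll n_3\sim k$. The commutator contributes $(\xi_1-\xi_2)/k$ times a symbol of size $1$, so the size is $\frac lk\,j\,(jl)^{-1/2}k^{1/2}\sim S_\bn$. The same count applies to $k^{1/2}w$ in place of $|D|v$. Thus
\begin{equation}\label{step2}
\Pi(c|D|v)\equiv A_*\ii\pa_\kappa\Pi v,\qquad k^{1/2}[\Pi^0,A_*]w\equiv0 .
\end{equation}

\smallskip
\noindent{\sc Step 3. The antiholomorphic terms.} In $H_1$ and $H_2$ the conjugated factor has the larger frequency. By Remark \ref{rem:weight}, $k^{1/2}H_1$ and $H_2$ have weight $k^{1/2}\delta_k$. So the remainder in Lemma \ref{lem:freeze}(iv) is negligible.

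The main term is trilinear, with first input $P\gamma$. Apart from $\gamma^{-1}\Pi^0$, its multiplier is $\pm(\xi_2-\xi_3)_+\xi_3/\xi_1$, which is real. Here $n_1\gtrsim k$ and $n_3\lesssim n_2$, and the size is at most
\[
\frac{\min(n_1,n_2)}{n_1}\,n_3^{1/2}\max(1,k/n_2)^{1/2}\lesssim n_3^{1/2}\min(1,n_2/k)^{1/2}\lesssim S_\bn .
\]
Hence $k^{1/2}\Pi H_1\equiv\Pi H_2\equiv0$.

\smallskip
\noindent{\sc Step 4. Freezing the cubic terms.} Summing \eqref{mins} over the output frequency, $\cM$ has norm $O(m'\log(2m/m'))$ on dyadic inputs whose two smaller frequencies are $m'\leq m$. In $N_1$ some factor $R$ has a frequency comparable to the largest one, except in the terms $\cM(R,R,Y)$ where $Y$ is at least $C_0$ times higher than both factors $R$. There $\cM(R,R,Y)=\Gamma(R,R)Y$. Consequently
\begin{equation}\label{Ndec}
N_1=\sum_mA^{(m)}Y_{\geq C_0m}+\sum_m\delta_m^2O_m,\qquad N_2=\sum_mm^{1/2}\delta_m^2O_m,
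\end{equation}
where each $O_m$ has frequencies $\lesssim m$. In particular $\sT N_2$ has weight $k^{1/2}\delta_k^2$.

The difference $\sT(A^{(m)}Y_{\geq C_0m})-A^{(m)}w_{\geq C_0m}$ has frequencies $\lesssim m$ and is of the form $P[\delta_m^2O_m]+\delta_m^2O_m$. So $\sT N_1$ equals $\sum_m(A^{[m]}-1)w_m$, up to a function of weight $\delta_k^2$. Since $|A^{[m]}(\beta)-A_*(\al)|\lesssim\delta_m^2+\delta_k^2\la kh\ra$ and $|\pa A^{[m]}|\lesssim m\delta_m^2$, the function
\[
\sT N_1(\beta)-(A_*(\al)-1)w(\beta)
\]
has weight $\delta_k^2$. By Lemma \ref{lem:freeze}(iii) we may replace $\Pi$ by $\Pi^0$ on $k^{1/2}$ times this function, and on $\sT N_2$.

By the frequency supports, $\Pi^0\sT\cM(\un R,\un R,Y)=\Pi^0((A_*-1)w)$. Put $\tilde N_1=N_1-\cM(\un R,\un R,Y)$. By \eqref{Ndec}, the parts of $k^{1/2}\tilde N_1$ and $N_2$ at frequencies $\gtrsim k$ are $O(k^{1/2}\delta_k^2e_k)$ in $L^2$. So we may commute $\bar\rho$ with $\Pi^0$ on them. Together with \eqref{step2}, this gives
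\[
k^{1/2}\Pi\sT N_1\equiv k^{1/2}(A_*-1)\Pi w+k^{1/2}\bar\rho\,\Pi^0\tilde N_1,\qquad \Pi\sT N_2\equiv\bar\rho\,\Pi^0N_2 .
\]

\smallskip
\noindent{\sc Step 5. The potentials.} Split each input of $k^{1/2}\tilde N_1$ and $N_2$ as $\un f+(f-\un f)$. The terms with at least two high inputs have size $O(j^{1/2})$, so they are admissible. The terms in which both unconjugated inputs are low are annihilated by $\Pi^0$. For the others we use
\[
\Pi^0\cM(f,\un g,\un{\tilde f})=\Pi^0\big(f\,\Gamma(\un{\tilde f},\un g)\big)
\]
and the symmetry of $\cM$ in its first and third arguments. What remains is
\[
k^{1/2}\bar\rho\,\Pi^0\big[(\Gamma_*-2\bar\Gamma_*)R\big]\qquad\text{and}\qquad \bar\rho\,\Pi^0\big[(2\Gamma_*-\bar\Gamma_*)Y-\Gamma(\un Y,\un Y)R\big].
\]
The term with $\Gamma(\un Y,\un Y)$ has size $jk^{-1/2}$. The commutators of $\Pi^0$ with $\Gamma_*$ and $\bar\Gamma_*$ have size $j^{1/2}l/k$. Both sizes are $O(S_\bn)$. By \eqref{Ufrozen} and \eqref{trunc} we conclude that
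\[
k^{1/2}\bar\rho\,\Pi^0\tilde N_1\equiv(\Gamma_*-2\bar\Gamma_*)U_{2q},\qquad \bar\rho\,\Pi^0N_2\equiv(2\Gamma_*-\bar\Gamma_*)U_{2q+1}.
\]
Inserting Steps 1--5 in \eqref{vw} proves \eqref{Ueq}.
\end{proof}

\section{Quartic normal form}\label{sec:nf}

We now derive local conservation laws for \eqref{Ueq} and remove their quartic sources. For a polynomial $g(\zeta,\zeta')=\sum g_{aa'}\zeta^a\zeta'^{a'}$ set
\[
\cD[g]:=A_*^{-3}\sum g_{aa'}U_a\ov{U_{a'}},\qquad
\Sigma[g]:=(D_t+\tau)\cD[(\zeta+\zeta')g]+k^{-1/2}\pa_\kappa\big(A_*\cD[g]\big).
\]
Both are real when $g$ is real and symmetric. Let $\Theta(t,\al)$ be a real periodic $C^1$ function, and put
\[
[\Theta]:=\|D_t\Theta\|_\infty+k^{-1/2}\log(2k)\|\Theta'\|_\infty .
\]

\begin{proposition}{\bf (Normal form for the densities)}\label{prop:nf}
Let $g$ be real and symmetric. Then $\|\Sigma[g]\|_1\lesssim(k^{1/2}\delta_k^2+\K)e_k^2$. Moreover there is a real functional $\mathcal C_k$ of $(Y,R,\Theta)$ such that
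\[
|\mathcal C_k|\lesssim\delta_k^2e_k^2\|\Theta\|_\infty,\qquad
\Big|\int_\T\Theta\,\Sigma[g]\,d\kappa-\frac d{dt}\mathcal C_k\Big|\lesssim\K e_k^2\|\Theta\|_\infty+\delta_k^2e_k^2[\Theta].
\]
\end{proposition}

\subsection{Quartic forms}
For fixed $p=(p_1,p_2)$ we diagonalize the linear system of Lemma \ref{lem:crude}. Let $\hat f(\xi)$ be the coefficient of $e^{-\ii\xi\al}$ in $f$. For $\om=\pm\sqrt\xi$ set
\[
u(\om)=\tfrac12\big(\hat Y(\xi)+\om\sqrt{p_1/p_2}\,\hat R(\xi)\big).
\]
The linear system becomes $\pa_tu=\ii\sqrt{p_1p_2}\,\om u$. Both $\hat Y$ and $\xi^{1/2}\hat R$ are real combinations of $u(\pm\sqrt\xi)$. We now regard symbols as real functions of $p$ and $(\om_1,\dots,\om_4)$, supported in $\xi_i=\om_i^2\sim n_i$. Put
\begin{gather*}
\Omega=\om_1-\om_2+\om_3-\om_4,\qquad \Xi=\xi_1-\xi_2+\xi_3-\xi_4,\\
\Lambda[\fm]=\int_\T\Theta\sum\fm(p,\om)\,\ell(\xi_1-\xi_2)\,u(\om_1)\ov{u(\om_2)}u(\om_3)\ov{u(\om_4)}\,e^{-\ii\Xi\al}\,d\kappa ,
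\end{gather*}
with $p=p(\al)$ throughout. Equivalently, $\Lambda[\fm]$ is a rapidly convergent real combination of integrals
\begin{equation}\label{sep4}
\int_\T\Theta\,\fm_0(p)\,L(u_1\bar u_2)\,u_3\bar u_4\,d\kappa,\qquad u_i=\Phi_{n_i}Y\ \text{ or }\ \Phi_{n_i}|D|^{1/2}R .
\end{equation}
Placing the two highest factors in $L^2$, each of these is $O(\|\Theta\|_\infty e_n^2\delta_l\delta_j)$.

We consider the blocks with $n_4=k$ and their permutations, keeping the numbers $S_\bn$ and $c_\bn$. A quantity is \emph{removable} if it equals
\begin{equation}\label{removable}
\frac d{dt}O\big(c_\bn\|\Theta\|_\infty\big)+O\Big(c_\bn\big((n^{1/2}\delta_j+\K)\|\Theta\|_\infty+[\Theta]\big)\Big),
\end{equation}
where the term under the derivative is a functional of $(Y,R,\Theta)$.

If $j\sim k$, the commutator of $L$ with $\Theta\fm_0(p)\gamma$ has norm
\[
O\big(\delta_j\|\Theta\|_\infty+k^{-1}\log(2k)\|\Theta'\|_\infty\big).
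\]
So in this case $L$ may be moved from one pair of \eqref{sep4} to the other, at a removable cost. If $n_4=k$ and $L\neq{\rm Id}$ acts on the higher pair, then $j\sim k$. After relabelling, we may therefore assume that $n_1\sim n_2\sim j$ whenever $L\neq{\rm Id}$.

\begin{lemma}{\bf (Homological equation)}\label{lem:hom}
If $\mathfrak a$ has size $S_\bn l^{-1/2}$ and $\mathfrak b$ has size $S_\bn(ln)^{-1/2}$, then $\Im\Lambda[\Omega\mathfrak a+\Xi\mathfrak b]$ is removable.
\end{lemma}

\begin{proof}
The symbols $\Omega\mathfrak a$ and $\Xi\mathfrak b$ have size $n^{1/2}S_\bn l^{-1/2}$. So replacing $p$ by $p^{[j]}$ costs $c_\bn n^{1/2}\delta_j\|\Theta\|_\infty$, which is allowed. Let $\tilde\Lambda$ denote the forms with $p^{[j]}$.

In $\Lambda[\Xi\mathfrak b]$ we make this replacement also in $d\kappa=(p_2/p_1)d\al$. The factor $\Xi$ is $\ii\pa_\al$ applied to $L(u_1\bar u_2)u_3\bar u_4$. Integration by parts gives the bound $c_\bn n^{-1/2}(j\delta_j\|\Theta\|_\infty+\|\Theta'\|_\infty)$.

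For the other term take $C=-\Re\tilde\Lambda[\mathfrak a/\sqrt{p_1p_2}]$, which is $O(c_\bn\|\Theta\|_\infty)$. We differentiate it in the form \eqref{sep4}, using \eqref{deftau} and Lemma \ref{lem:crude}. In the linear terms of that lemma, we move $A$ and $c$ outside $L$ and replace them by the components of $p^{[j]}$. The result is $\Im\tilde\Lambda[\Omega\mathfrak a]$, with a relative error $n^{1/2}\delta_j$. The other terms are the following.

$\bullet$ The terms with $D_t\Theta$ and $\tau$ are allowed by \eqref{removable}. So is the $L^\infty$ part of $D_tp^{[j]}$.

$\bullet$ The commutator $[D_t,L]=[b,L]\pa_\al$ acts on a product with frequencies $\lesssim j$. It costs $j^{1/2}\delta_j$ by Lemma \ref{lem:prod}(i).

$\bullet$ If $\mathcal F_{n_i}$ replaces one of the two highest factors, we use $\|\mathcal F_{n_i}\|_2\lesssim n^{1/2}\delta_ne_n$.

$\bullet$ If $\mathcal F_{n_i}$ replaces a lower factor, or $\mathcal F_j$ comes from $D_tp^{[j]}$, we split its series at $m=n$. The lower part is $O(n^{1/2}\delta_n^2)$ in $L^\infty$. The upper part is $O(n^{1/2}\delta_ne_n)$ in $L^2$, and then we place one of the highest factors in $L^\infty$. In both cases this term and the two highest factors together contribute $n^{1/2}\delta_n^2e_n^2$. This suffices, because $\delta_n^2\leq\delta_{n_i}\delta_j$.
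\end{proof}

\begin{lemma}{\bf (Division)}\label{lem:div}
If $\fm$ has size $S_\bn$, then $\Im\Lambda[\fm]$ is removable.
\end{lemma}

\begin{proof}
We reduce to Lemma \ref{lem:hom}. As $\fm$ is real, applying the permutation $(12)(34)$ to its variables conjugates $\Lambda[\fm]$. So we may antisymmetrize $\fm$ under this permutation. Fix constants $1\ll C_1\ll C_2$. The quotients produced below by Taylor's formula are multiplied by a cutoff equal to $1$ on the support of the symbol.

\smallskip
\noindent\emph{Case a) $l\leq n/C_1$.} If the two highest entries are $n_1,n_3$ or $n_2,n_4$, then $|\Xi|\sim n$ and we divide by $\Xi$. Otherwise we may assume that they are $n_3,n_4$. Where $\om_3\om_4<0$ we have $|\Omega|\sim n^{1/2}$, and we divide by $\Omega$. Where $\om_3\om_4>0$, set
\[
x=\om_1-\om_2,\qquad y=\om_3-\om_4,\qquad \varsigma=\om_1+\om_2,\qquad \varsigma'=\om_3+\om_4 .
\]
Then $|\varsigma'-\varsigma|\sim n^{1/2}$ and
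\[
x=\frac{\varsigma'\Omega-\Xi}{\varsigma'-\varsigma},\qquad y=\frac{\Xi-\varsigma\Omega}{\varsigma'-\varsigma}.
\]
So it suffices to write $\fm$ as a combination of $x$ and $y$ with coefficients of size $S_\bn l^{-1/2}$. If $n_1\not\sim n_2$, then $|x|\sim l^{1/2}$ and this is immediate. If $n_1\sim n_2$, the antisymmetrized symbol vanishes at $x=y=0$, and Taylor's formula applies.

\smallskip
\noindent\emph{Case b) $l>n/C_1$ and $j\leq n/C_2$.} If $\Omega=\Xi=0$ and one $\om_i$ vanishes, then a second one vanishes as well. By compactness, $\Omega^2/n+\Xi^2/n^2\gtrsim1$ on the support of $\fm$ when $C_2$ is large. We divide by this function.

\smallskip
\noindent\emph{Case c) All entries are comparable to $k$.} Now $L$ can be moved between the pairs, so we may also symmetrize under $(13)(24)$. Then $\fm$ is odd under both $(12)(34)$ and $(14)(23)$. Use the linear coordinates $\Omega$ and
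\[
\varsigma=\textstyle\sum\om_i,\qquad x=\om_1-\om_2-\om_3+\om_4,\qquad y=\om_1+\om_2-\om_3-\om_4 .
\]
The two permutations reverse the signs of $(\Omega,x)$ and of $(\Omega,y)$ respectively. Hence $\fm|_{\Omega=0}$ is odd in $x$ and in $y$. Taylor's formula gives $\fm=\Omega\mathfrak a+xy\,\mathfrak b$, with sizes $S_\bn n^{-1/2}$ and $S_\bn n^{-1}$. We conclude with the identity $xy=2\Xi-\varsigma\Omega$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:nf}}
Let $f=(\zeta+\zeta')g$. The first term of \eqref{Ueq} acts on densities as multiplication by $\ii k^{1/2}A_*(\zeta-\zeta')$, and $\pa_\kappa$ acts as multiplication by $-\ii k(\zeta^2-\zeta'^2)$. So the quadratic terms of $\Sigma[g]$ cancel. By \eqref{DtA}, the derivative of $A_*^{-3}$ cancels the potential $-3\Im\Gamma_*$. Thus, up to $O_{L^1}(\K e_k^2)$,
\begin{equation}\label{Sigma}
\begin{aligned}
\Sigma[g]={}&-2A_*^{-3}\sum f_{aa'}\Im(\mathsf G_a\ov{U_{a'}})-2k^{-1/2}(\pa_\kappa A_*)\cD[g]\\
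&-\ii\Re\Gamma_*\,\cD\big[f(-\zeta,\zeta')-f(\zeta,-\zeta')\big].
\end{aligned}
\end{equation}
Each of the three terms is $O(k^{1/2}\delta_k^2e_k^2)$ in $L^1$, which proves the first claim.

Multiply by $\Theta$ and integrate. Replace $A_*^{-3}$ by $A^{-3}$, and each $U_a$ by its main term in \eqref{Ufrozen}. In the first term move the outer multiplier of \eqref{sep} onto the fourth factor. These changes cost
\[
k^{1/2}\delta_k^2e_k^2\big(\delta_k\|\Theta\|_\infty+k^{-1}\|\Theta'\|_\infty\big),
\]
which is allowed. As $\rho\bar\rho=c$, the first term becomes a sum of forms $\Im\Lambda[\fm]$ with real symbols of size $S_\bn$.

The second term is of the same kind. Indeed it is real, and $\pa_\al A_*$ has multiplier $-\ii(\xi_1-\xi_2)\min(\xi_1,\xi_2)$. This gives the size $k^{-1/2}\,lj\,(lj)^{-1/2}\sim S_\bn$.

For the third term, note that in the variables $u(\om)$ the main term of $U_a$ is that of $U_0$ multiplied by $(\om/\sqrt{\gamma k})^a$. Since $f$ is symmetric, $f(-\zeta,\zeta')-f(\zeta,-\zeta')$ is divisible by $\zeta-\zeta'$. So this term is a sum of forms $\Im\Lambda[(\om_3-\om_4)\mathfrak a]$, with $\mathfrak a$ of size $(j/k)^{1/2}\sim S_\bn l^{-1/2}$. Write $(\om_3-\om_4)\mathfrak a=\Omega\mathfrak a-(\om_1-\om_2)\mathfrak a$. The last symbol has size $S_\bn$.

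By Lemmas \ref{lem:hom} and \ref{lem:div} every block is removable. Summing \eqref{removable} by means of \eqref{sum4} completes the proof. \qed

\section{Long time existence}\label{sec:lte}

\subsection{Energy estimate and proof of Theorem \ref{thm:energy}}
For each $k$ apply Proposition \ref{prop:nf} with $g=\zeta+\zeta'$ and $\Theta=1$. Define
\[
E_s:=\sum_kk^{2s-1}\Big(\int_\T\cD[(\zeta+\zeta')^2]\,d\kappa-\mathcal C_k\Big).
\]
By \eqref{deftau}, the derivative of the $k$-th bracket is $O(\K e_k^2)$. Since $\rho$, $\gamma$ and $A_*$ are $1+O(\delta_1)$, \eqref{Ufrozen} gives
\begin{equation}\label{Uflat}
U_0=k^{1/2}R_k+\delta_1O_k,\quad U_1=Y_k+\delta_1O_k,\quad U_2=k^{-1/2}|D|R_k+\delta_1O_k .
\end{equation}
So the bracket equals $2\|Y_k\|_2^2+2\||D|^{1/2}R_k\|_2^2+O(\delta_1e_k^2)$. For small $\delta_1$, both claims in \eqref{energy} follow from \eqref{env}. \qed

\subsection{The interaction Morawetz estimate}\label{sec:mor}

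\begin{proposition}{\bf (Dispersive bound)}\label{prop:mor}
Let $\frac{13}{12}<s\leq\frac{11}{10}$. If a smooth solution satisfies $\|(Y,R)\|_s\leq\e\ll1$ on an interval $I$ of length at most $1$, then $\int_I\K\,dt\lesssim\e^3$.
\end{proposition}

\begin{proof}
Let $\sigma_0=s-1$. Then $e_k\lesssim\bar e_k:=\e k^{-1/2-\sigma_0}$ and, by Bernstein's inequality, $\delta_k\lesssim k^{1/2}\bar e_k$.

\smallskip
\noindent{\sc Step 1. The interaction functional.} Fix $k$ and a real polynomial $f=\sum f_a\zeta^a$. Put
\[
W_a=\sum_{a'}f_{a'}U_{a+a'},\qquad J_f=\Im(W_1\ov{W_0}),\qquad g_i=(\zeta+\zeta')^if(\zeta)f(\zeta'),
\]
and $\cD_i=\cD[g_i]$, $\Sigma_i=\Sigma[g_{i-1}]$. Let $\la\cdot\ra_\kappa$ be the average with respect to $d\kappa$. For $i=1,2$ define periodic functions $\Theta_i$ by
\[
\pa_\kappa\Theta_i=\cD_i-\la\cD_i\ra_\kappa,\qquad \la\Theta_i\ra_\kappa=0 .
\]
The definition of $\Sigma_i$ and \eqref{deftau} give
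\begin{equation}\label{Theta}
\pa_\kappa\big(D_t\Theta_i+k^{-1/2}A_*\cD_{i-1}\big)=\Sigma_i-\tau\la\cD_i\ra_\kappa-\tfrac d{dt}\la\cD_i\ra_\kappa .
\end{equation}
The right side has zero average, so it is $O((k^{1/2}\delta_k^2+\K)e_k^2)$ in $L^1$. Also $\la(D_t+\tau)\Theta_i\ra_\kappa=0$. Since $ke_k^2\lesssim1$, we obtain
\begin{equation}\label{Thetab}
\|\Theta_i\|_\infty\lesssim e_k^2,\qquad [\Theta_i]\lesssim k^{-1/2}\log(2k)\,\delta_k^2+\K e_k^2 .
\end{equation}
Let $\mathcal I=\int_\T\Theta_1\Theta_2'\,d\al=O(e_k^4)$. When we differentiate it with \eqref{Theta}, the terms containing $b$ cancel, and
\[
\frac{d\mathcal I}{dt}=k^{-1/2}\!\int_\T A_*(\cD_1^2-\cD_0\cD_2)\,d\kappa+\int_\T(\Theta_1\Sigma_2-\Theta_2\Sigma_1)\,d\kappa+O\big((1+\K)e_k^4\big).
\]

\noindent{\sc Step 2. Positivity.} With $Q=\Re(W_2\ov{W_0})-|W_1|^2$ we have
\[
\cD_0\cD_2-\cD_1^2=A_*^{-6}\big(4J_f^2+2|W_0|^2Q\big).
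\]
By \eqref{Ueq}, $D_tW_a=\ii k^{1/2}A_*W_{a+1}+O_{L^2}((k^{1/2}\delta_k^2+\K)e_k)$. The main terms give $D_t|W_0|^2=-2k^{1/2}A_*J_f$ and $D_tJ_f=k^{1/2}A_*Q$. Hence, using also \eqref{DtA}, the functional
\[
\mathcal J=2k^{-1}\int_\T A_*^{-6}|W_0|^2J_f\,d\kappa=O(\bar e_k^4)
\]
satisfies
\[
\frac{d\mathcal J}{dt}=k^{-1/2}\int_\T A_*^{-5}\big(-4J_f^2+2|W_0|^2Q\big)\,d\kappa+O\big(k^{-1/2}\delta_k^4\bar e_k^2+\K\bar e_k^4\big).
\]
So the main term of $\frac d{dt}(\mathcal I+\mathcal J)$ is $-8k^{-1/2}\int A_*^{-5}J_f^2\,d\kappa$. We treat the integrals of $\Theta_1\Sigma_2$ and $\Theta_2\Sigma_1$ by Proposition \ref{prop:nf} and \eqref{Thetab}. Integration over $I$ yields
\begin{equation}\label{mor}
\int_I\|J_f\|_2^2\,dt\lesssim k^{1/2}\bar e_k^4\Big(1+\int_I\K\,dt\Big)+\log(2k)\,\bar e_k^2\int_I\delta_k^4\,dt .
\end{equation}

\noindent{\sc Step 3. Pointwise bounds.} By polarization,
\[
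J_{\zeta^a+\zeta^{a+1}}-J_{\zeta^a}-J_{\zeta^{a+1}}=\Im(U_{a+2}\ov{U_a})=\frac1{2k}\pa_\kappa|U_a|^2 .
\]
Apply the inequality $\|F\|_\infty^3\lesssim\|F\|_1\|F'\|_2^2+\|F\|_1^3$ to $F=|U_a|^2$, for $a=0,1$. Then \eqref{mor} gives
\begin{equation}\label{L6}
\int_I\|U_a\|_\infty^6\,dt\lesssim\e^6k^{-\frac12-6\sigma_0}\Big(1+\int_I\K\,dt\Big)+\e^4k^{-4\sigma_0}\log(2k)\int_I\delta_k^4\,dt .
\end{equation}
Since $\sigma_0>1/12$, we can choose $\sigma$ with $\frac16<\sigma<\sigma_0+\frac1{12}$. Then also $\sigma<2\sigma_0\leq\frac15$. Let $\mathsf A=\sup_kk^\sigma d_k$, so that $\delta_k\leq\mathsf Ak^{-\sigma}$ and $\K\lesssim\mathsf A^3$. By \eqref{Uflat} and the smallness of $\delta_1$,
\[
\mathsf A\lesssim\sup_kk^\sigma\big(\|U_0\|_\infty+\|U_1\|_\infty\big).
\]
Multiply \eqref{L6} by $k^{6\sigma}$ and sum over $k$. The finite number $\mathsf X=\|\mathsf A\|_{L^6(I)}$ satisfies
\[
\mathsf X^6\lesssim\e^6(1+\mathsf X^3)+\e^4\mathsf X^4 .
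\]
Young's inequality gives $\mathsf X\lesssim\e$, and so $\int_I\K\,dt\lesssim\mathsf X^3\lesssim\e^3$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By reversibility we consider only $t\geq0$.

\smallskip
\noindent\emph{Step 1: Smooth data.} By Lemma \ref{lem:norms}, $\|(Y,R)(0)\|_s\lesssim\e$. Suppose that the smooth solution of Theorem \ref{thm:local} satisfies $\|(Y,R)\|_s\leq C_1\e$ on $[0,T]$, with $T\leq c_0\e^{-3}$. Proposition \ref{prop:mor}, applied with the exponent $\min(s,\frac{11}{10})$, gives
\[
\int_0^T\K\,dt\lesssim(C_1\e)^3(1+T)\leq C_1^3(\e^3+c_0).
\]
Choose $C_1$ large, and then $c_0$ and $\e_0$ small. Theorem \ref{thm:energy} gives $E_s(t)\leq2E_s(0)$, which improves the assumed bound. It also gives $E_5(t)\leq2E_5(0)$. By Lemma \ref{lem:norms} the $X^5$ norm stays bounded. So Theorem \ref{thm:local} and a continuity argument extend the smooth solution up to $c_0\e^{-3}$, with $X^s$ norm $O(\e)$.

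\smallskip
\noindent\emph{Step 2: Rough data.} The pairs $(Y_{\leq n},R_{\leq n})(0)$ define smooth data of size $O(\e)$ in $X^s$, which converge to $(\eta_0,\psi_0)$ in $C^1$. The corresponding solutions are bounded in $L^\infty([0,T_\e];X^s)$. By \eqref{ww} their time derivatives are uniformly bounded. So a subsequence of $(\eta,\psi)$ converges in $C([0,T_\e];H^{s'+1/2})$ for all $s'<s$.

For $s'>1$ this space embeds in a H\"older space $C^{1,\theta}$, on which $(\eta,\psi)\mapsto G(\eta)\psi\in C^0$ is continuous by the Schauder estimates. Hence $(V,B)$ converge uniformly, and by interpolation in $C([0,T_\e];H^{s'})$. The limit solves \eqref{ww} and inherits the $X^s$ bound. For $s>3/2$, uniqueness and continuity in $X^s$ follow from Theorem \ref{thm:local}, used with $s$ and with some $s'\in(3/2,s)$. \qed

\subsection{Standing waves and proof of Theorem \ref{thm:even}}
In this subsection subscripts are integers and denote Fourier coefficients. The letter $\mu$ stands for absolute constants, independent of $s$.

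\begin{lemma}{\bf (Quintic resonances)}\label{lem:res}
Let $|j_1|\geq\dots\geq|j_5|\geq1$, and let $\sigma_i=\pm1$ satisfy $\sum\sigma_ij_i=\sum\sigma_i|j_i|^{1/2}=0$. Then $|j_2|\geq|j_1|/4$ and $|j_3|\geq|j_1|^{1/2}/10$.
\end{lemma}

\begin{proof}
The first bound is clear. Suppose that the second fails. Square roots of distinct squarefree integers are rationally independent. So the terms $\sigma_i|j_i|^{1/2}$ for which $|j_i|$ has the same squarefree part as $|j_1|$ add up to zero. Since $3|j_3|^{1/2}<|j_1|^{1/2}$, they include $i=2$, and $\sigma_2=-\sigma_1$.

Write $|j_1|=d\,m_1^2$ and $|j_2|=d\,m_2^2$. If $m_1\neq m_2$, then $|j_1|-|j_2|\geq|j_1|^{1/2}$, contrary to $|j_1-j_2|\leq3|j_3|$. The same inequality excludes $j_1=-j_2$. So $j_1=j_2$, and the last three indices form a resonance. This is impossible, because $|j_3|^{1/2}=|j_4|^{1/2}+|j_5|^{1/2}$ forces $|j_3|>|j_4|+|j_5|$.
\end{proof}

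By approximation as above, we may assume that the even datum is smooth.

\smallskip
\noindent\emph{Step 1: Normal form with loss of derivatives.} In the variable $z=2^{-1/2}(|D|^{-1/4}\eta+\ii|D|^{1/4}\psi)$ the system \eqref{ww} is Hamiltonian. Its vector field is analytic near $0$ in high Sobolev spaces, with a bounded loss of derivatives \cite{BMV}. Its Taylor coefficients conserve momentum and grow polynomially.

A nonzero sum of at most five terms $\pm|j_i|^{1/2}$ is an algebraic integer of degree at most $32$, whose conjugates are $O(\max|j_i|^{1/2})$. So its modulus is $\gtrsim\max|j_i|^{-16}$. Hence the three formal Birkhoff steps of degrees $3$, $4$ and $5$ have generators with polynomially growing coefficients. These generators are invariant under translations and under $x\mapsto-x$.

Let $\tilde z$ be the normal form variable, truncated at degree four as a polynomial in $z$. It is even. With $q=s-\mu$ we have $\|\tilde z-z\|_{H^q}\lesssim\|z\|_{H^s}^2$, and $\tilde z$ solves the normal form equations of degree five up to $O(\|z\|_{H^s}^5)$ in $H^q$.

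By \cite{DZ,CW}, see \cite[Theorem 1.1 and Section 7.1]{BFP}, the quartic normal form is the following function of $I_n=|\tilde z_n|^2$:
\begin{equation}\label{H4}
H^{(4)}=\frac1{2\pi}\sum_{n,m}nm\min(|n|,|m|)I_nI_m-\frac1{4\pi}\sum_n|n|^3I_n^2 .
\end{equation}
The first sum and its gradient vanish when $I_n=I_{-n}$.

\smallskip
\noindent\emph{Step 2: The bootstrap.} Assume that
\begin{equation}\label{boot}
\|z\|_{H^q}\leq C_1\e,\qquad \|(\eta,\psi)\|_{X^s}\leq\e^{9/10}
\end{equation}
on $[0,T]$, where $T\leq c_0\e^{-3}\log(1/\e)$ and $\|z(0)\|_{H^q}\leq C_1\e/2$. Then $\|(\eta,\psi)\|_{X^{q-2}}\lesssim\e$, and so $\K\lesssim\e^3$. Theorem \ref{thm:energy} gives $\|(\eta,\psi)\|_{X^s}\lesssim\e^{1-Cc_0}$. For small $c_0$ this improves the second bound in \eqref{boot}. It remains to improve the first.

For $n\geq1$ write $\tilde z_n=\e\,e^{-\ii\sqrt n\,t}y_n$. From now on $I_n=|y_n|^2$, and a dot is the derivative in $\mathsf t=\e^3t$. With $\lambda_n=n^3/2\pi$,
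\begin{equation}\label{slow}
\dot y_n=\ii\e^{-1}\lambda_nI_ny_n-\ii\pa_{\bar y_n}\mathsf Z+O_{H^q}(\e^{1/2}).
\end{equation}
Here $\mathsf Z=\sum\mathsf Z_\nu$ is a real sum of quintic monomials with polynomially growing coefficients, whose indices obey Lemma \ref{lem:res}. Let $\nu_n$ be the exponent of $y_n$ in $\mathsf Z_\nu$ minus that of $\bar y_n$. The contribution of $\mathsf Z$ to $\dot I_n$ is $\ii\sum\nu_n\mathsf Z_\nu$.

Let $N=\lfloor\log^{1/2}(1/\e)\rfloor$, so that $\mathsf t\lesssim N^2$. Since $|y_n|\lesssim n^{-q}$, Lemma \ref{lem:res} shows that the monomials with largest index $m$ have total size $O(m^{\mu-5q/2})$. Therefore, for large $q$,
\begin{equation}\label{tail}
\Big|\frac d{d\mathsf t}\sum_{n>N}n^{2q}I_n\Big|\lesssim N^{\mu-q/2},\qquad
\dot I_n=\ii\sideset{}{'}\sum\nu_n\mathsf Z_\nu+O(N^{\mu-5q/2})\quad(n\leq N).
\end{equation}
The primed sum runs over the monomials whose indices are all $\leq N$.

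\smallskip
\noindent\emph{Step 3: Confinement of the first $N$ actions.} Fix a time $\mathsf t_0$. By Dirichlet's theorem there are an integer $1\leq Q\leq\e^{-1/4}$ and $I^*\in\R^N$ such that
\[
Q\lambda_nI_n^*\in\Z,\qquad \lambda_n|I_n(\mathsf t_0)-I_n^*|\leq2Q^{-1}\e^{1/(4N)}\leq2Q^{-1}e^{-N/4}.
\]
Put $\mathsf D^2=\sum_{n\leq N}\lambda_n(I_n-I_n^*)^2$ and $r=Q^{-1}N^{-3q}$. For small $\e$ we have $\mathsf D(\mathsf t_0)\leq r/2$. As long as $\mathsf D\leq r$, we have $|\nu\cdot\lambda(I-I^*)|\leq1/(2Q)$. So we can write
\[
\nu\cdot\lambda(I-I^*)=f_\nu\;\nu\cdot\lambda I,\qquad |f_\nu|\leq1,\quad |\dot f_\nu|\lesssim QN^\mu .
\]
Indeed, if $\nu\cdot\lambda I^*=0$ we take $f_\nu=1$, and otherwise $|\nu\cdot\lambda I|\geq1/(2Q)$. By \eqref{slow}, $\ii(\nu\cdot\lambda I)\mathsf Z_\nu=\e\dot{\mathsf Z}_\nu+O(\e N^\mu)$. Hence \eqref{tail} gives
\[
\frac d{d\mathsf t}\Big(\frac12\mathsf D^2-\e\sideset{}{'}\sum f_\nu\mathsf Z_\nu\Big)=O\big(\e QN^\mu+rN^{\mu-5q/2}\big).
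\]
Since $\e Q^3\leq\e^{1/4}$, we have $\e QN^{\mu+2}\ll r^2$. So if $\mathsf D$ first reaches $r$ at a time $\mathsf t_1$, then
\[
r\lesssim N^{\mu-5q/2}(\mathsf t_1-\mathsf t_0).
\]
We then start again from $\mathsf t_1$, with new $Q$ and $I^*$. There are finitely many such intervals, because $r\geq\e^{1/4}N^{-3q}$. On each of them the actions move by $O(r)$, and on the last one $r\leq N^{-3q}$. Adding up from $\mathsf t_0=0$,
\[
|I_n(\mathsf t)-I_n(0)|\lesssim N^{\mu+2-5q/2},\qquad n\leq N .
\]
Together with \eqref{tail}, this shows that $\sum n^{2q}I_n$ varies by $O(N^{\mu+3-q/2})$. If $s$ exceeds an absolute constant, this tends to $0$ with $\e$. Thus $\|z(t)\|_{H^q}\leq C_1\e/2+o(\e)$, which improves \eqref{boot}. Theorem \ref{thm:local} and a continuity argument conclude the proof. \qed

\begin{remark}\label{rem:even}
Without the symmetry, \eqref{H4} is not definite in the resonant directions. Let $\mathbf e_n$ be the coordinate vectors of the actions. Both $3\mathbf e_1-\mathbf e_{-1}-\mathbf e_4$ and $2\mathbf e_1-2\mathbf e_9+\mathbf e_{16}$ come from five-wave resonances, and $2\pi H^{(4)}$ takes on them the values $11$ and $-1684$. So Step 3 does not apply to general data.
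\end{remark}

\appendix
\section{Changes of variables}\label{app}

\subsection{Proof of Lemma \ref{lem:freeze}}
Write $\gamma=\gamma(\al)$ and
\[
\vartheta=\Delta_h\kappa-\gamma h=-\int_0^h\Delta_{h'}\gamma\,dh',\qquad \kappa_\theta=\gamma h+\theta\vartheta,\quad0\leq\theta\leq1 .
\]
Then $|\kappa_\theta|\geq|h|/2$. The piece $\gamma_m$ contributes $\min(1,m/k)\la kh\ra^2O_m$ to $k\vartheta$. In particular $|k\vartheta|+|\pa_h\vartheta|\lesssim\delta_k\la kh\ra^2$. Let $\mathcal T_\theta$ be defined with $\kappa_\theta$ in place of $\Delta_h\kappa$. Then
\[
\pa_\theta^N\mathcal T_\theta F=\int kK^{(N)}(k\kappa_\theta)(k\vartheta)^NF\,dh ,
\]
and the case $N=1$ gives (i).

Now let $F$ be slow, with $|F|\leq\la kh\ra$. Fix $N_0\geq2$ with $\frac15+\frac s{N_0}<1$, and expand at $\theta=0$ to order $N_0$. Split $\vartheta=\vartheta^\flat+\vartheta^\sharp$ by cutting $\gamma$ at frequency $k/(16N_0)$. For $N<N_0$ the function $h\mapsto(\vartheta^\flat)^NF$ has spectrum in $[-k/4,k/4]$, so its integral against $K^{(N)}(k\gamma h)$ vanishes. Since $k\vartheta^\sharp=\la kh\ra^2O_k$, the $N$-th Taylor coefficient is zero for $N=0$, and is $O(\delta_k^{N-1}e_k)$ in $L^2$ for $N\geq1$. The remainder obeys the same bound with $N=N_0$, because
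\[
\|k\vartheta\|_{2N_0}\lesssim\la kh\ra^2\sum_m\min(1,m/k)\,\delta_m^{1-1/N_0}e_m^{1/N_0}\lesssim\la kh\ra^2\delta_k^{1-1/N_0}e_k^{1/N_0}.
\]
This proves (ii). It also shows that the remainder after the linear term is $O(\delta_ke_k)$.

For (iii) and (iv) consider
\[
\Pi_\theta F=\int kK(k\kappa_\theta)\,\pa_h\kappa_\theta\,F\,dh=\int K_1(k\kappa_\theta)\,\pa_\beta F\,dh ,
\]
which equals $\Pi^0F$ at $\theta=0$ and $\Pi F$ at $\theta=1$. On $F^\sharp$ we use the first formula and argue as for (i). On $F^\flat$ we use the second and argue as for (ii). For $N=1,2$, the Taylor remainder of order $N$ is then $O(\lambda\delta_k^Ne_k)$ in $L^2$.

The case $N=1$ is the first claim of (iii). A function $f$ of order $\mu$ has weight $k^{-\mu}$. The $L^\infty$ bound for it follows from the first formula applied to $f(\beta)-f(\al)$, together with Lemma \ref{lem:prod}(i).

If $f=\bar Pf$, then $\Pi^0f=0$, and the linear term is $\int kK(k\gamma h)\,\vartheta\,f'(\al-h)\,dh$. Now $\vartheta$ is an affine function of $h$ minus $(\pa_\al^{-1}P\gamma+\pa_\al^{-1}\bar P\gamma)(\al-h)$. Only the term with $P\gamma$ can create holomorphic frequencies. This gives (iv). \qed

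\subsection{Eulerian and conformal norms}

\begin{lemma}\label{lem:norms}
Let $s>1$. If one of $\|(\eta,\psi)\|_{X^s}$ and $\|(Y,R)\|_s$ is small enough, then the two are comparable. If $\|Y\|_\infty$ is small, then a bound on $\|(Y,R)\|_s$ implies a bound on $\|(\eta,\psi)\|_{X^s}$.
\end{lemma}

\begin{proof}
Let $x(\al)=\Re Z$. We have
\begin{equation}\label{conv}
\log Z'=2\ii P\big[\arctan(\eta_x\circ x)\big],\qquad R=(V-\ii B)\circ x,\qquad \psi_x=V+B\eta_x .
\end{equation}
If $x$ is bi-Lipschitz, composition with $x$ or $x^{-1}$ is bounded on $H^r$ for $0\leq r\leq1$, by interpolation. If also $x'\in H^{r_0}$ with $r_0>1/2$, the chain rule and induction extend this to $r\leq r_0+1$. Since $\eta_x\circ x=\Im Z'/\Re Z'$, this bounds the Eulerian norm in terms of the conformal one.

Conversely, let $\|(\eta,\psi)\|_{X^s}=\e$ be small. The interface is of class $C^{1,\theta}$, so $Z'$ is continuous and nonzero by Kellogg's theorem. From
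\[
\|x'-1\|_2=\|\Im Z'\|_2\lesssim\e\|x'\|_2
\]
we see that $x$ is bounded in $C^{1/2}$. Then $\eta_x\circ x$ is $O(\e)$ in a H\"older norm, and \eqref{conv} gives $\|Z'-1\|_\infty\lesssim\e$. Iterating \eqref{conv} with the composition estimate, we get $\|Z'-1\|_{H^r}\lesssim\e$ for $r=\min(i,s-\frac12)$ and $i=1,2,\dots$. The bounds for $Y$ and $R$ follow.
\end{proof}

\end{document}
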